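\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\title{Disc and ball discrepancy below Beck's logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11K38, 11P21, 42B10, 52C35, 60J80}
\keywords{Irregularities of distribution, Discrepancy, Gauss circle problem, Kakeya sets, Branching processes, Spherical caps.}

\begin{document}

\begin{abstract}
By results of Beck and Montgomery, the smallest possible discrepancy of $N$ points in $\T^d$ with respect to balls lies between $N^{-\frac12-\frac1{2d}}$ and $N^{-\frac12-\frac1{2d}}(\log N)^{1/2}$. We lower the exponent of the logarithm to $\frac14+o(1)$ in every dimension $d\ge2$. In the plane we go further and construct sets $Z$ of $N$ points whose discrepancy with respect to all discs satisfies
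$$D(Z)\lesssim N^{-\frac34}(\log N)^{\frac3{14}}(\log\log N)^2.$$
The exponent $\frac3{14}$ is smaller than the exponent $\frac14$ which Hardy's theorem on the circle problem imposes on the square lattice. The construction uses rational rotations to steer the Fourier modes of a lattice into a random Kakeya set. The same bounds hold for Lipschitz densities, on hyperbolic manifolds, and for spherical caps whose radii stay away from $\pi/2$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Beck's logarithm.}
A basic question on \emph{irregularities of distribution} is how evenly $N$ points can be spread with respect to balls. For a set $Z\subset\T^d$ of $N$ points, $d\ge2$, let
$$D(Z)=\sup_B\left|\frac1N\,\#(Z\cap B)-|B|\right|,$$
where $B$ runs over all balls of radius at most $1/2$. The work of Beck \cite{beck87,BC} and Montgomery \cite{mont} gives
\begin{equation}\label{e.beck}
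N^{-\frac12-\frac1{2d}}\lesssim_d\ \inf_{\#Z=N}D(Z)\ \lesssim_d N^{-\frac12-\frac1{2d}}(\log N)^{\frac12},
\end{equation}
and the same two bounds hold for spherical caps on $\Sp^d$ \cite{beck84a,beck84b}. The lower bound is an $L^2$ estimate; in Montgomery's approach it comes from his lemma on exponential sums. The upper bound is attained by placing one random point in each of $N$ small cells. The discrepancy of a single ball is then approximately Gaussian, and the logarithm is the price of controlling all balls at once.

One may hope to avoid this price by using a lattice. However, lattices carry a logarithm of their own.

\begin{theorem*}[Hardy \cite{hardy}]
There are $c>0$ and arbitrarily large $t$ such that
\begin{equation}\label{e.hardy}
\left|\#\{\xi\in\Z^2:|\xi|\le t\}-\pi t^2\right|\ge c\,t^{\frac12}(\log t)^{\frac14}.
\end{equation}
\end{theorem*}

Thus the square grid in $\T^2$ has $D(Z)\gtrsim N^{-3/4}(\log N)^{1/4}$ for infinitely many $N$. The reason is that the Fourier modes of the lattice enter the error term with phases $t|\xi|$, and about $\log t$ of these phases can be aligned by a suitable choice of the radius. Soundararajan \cite{sound} has improved \eqref{e.hardy} by a power of $\log\log t$.

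\subsection{Related recent results}
The $L^2$ theory is by now well developed. Bilyk, Dai and Steinerberger \cite{BDS} extended Montgomery's lemma to compact manifolds and refined Beck's lower bound on the sphere. Brandolini, Gariboldi and Gigante \cite{BGG} then obtained the lemma on manifolds in its sharp form. The upper bound in \eqref{e.beck} has been carried over to metric measure spaces \cite{BCCGT}.

For the supremum, the logarithm has been removed for some families with flat boundaries: by Matou\v{s}ek \cite{mat95} for half-spaces and, very recently, by Smirnov \cite{smirnov} for triangles. For balls, whether it can be removed is listed as an open question in \cite{BEGLM}, and we know of no published improvement of either side of \eqref{e.beck}.

\section{Main results}\label{s.main}

We improve the upper bound in \eqref{e.beck} in two steps. First we halve the exponent of the logarithm, in every dimension. Then, in the plane, we pass below the exponent in Hardy's theorem.

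It is convenient to work in a setting that covers several geometries. Let $\Omega\subset\R^d$ be a bounded open set such that $|\{y\in\Omega:\operatorname{dist}(y,\partial\Omega)<t\}|\lesssim t$ for all $t>0$. Let $\rho$ be a Lipschitz probability density on $\Omega$ with $\inf\rho>0$, and write $\rho(B)=\int_{B\cap\Omega}\rho$. For $R>0$ and an $N$-point set $Z\subset\Omega$, put
$$D_{\rho,R}(Z)=\sup_{x\in\R^d,\ 0<r\le R}\left|\frac1N\,\#\big(Z\cap B(x,r)\big)-\rho\big(B(x,r)\big)\right|.$$
Balls are closed, and implied constants may depend on $\Omega$, $\rho$ and $R$.

\subsection{Balls in every dimension.}

\begin{theorem}\label{t.1}
Let $d\ge2$. For every $N\ge3$ there is a set $Z\subset\Omega$ of $N$ points with
$$D_{\rho,R}(Z)\lesssim N^{-\frac12-\frac1{2d}}(\log N)^{\frac14}(\log\log N)^{\frac12}.$$
\end{theorem}

We start from a lattice and move each point randomly by a small fraction $\delta$ of the spacing. Randomly displaced lattices are classical; see \cite{GS}, and \cite{CT} for their $L^2$ discrepancy. In units of $N^{-\frac12-\frac1{2d}}$, the displacement costs $\sqrt{\delta\log N}$, and it damps all but about $\delta^{-d}$ Fourier modes.

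The surviving modes fall into only about $\delta^{-2}$ groups of equal length $|\xi|$, and all modes in a group oscillate with the radius in the same way. We cut the lattice into a polylogarithmic number of pieces and shift these independently. This creates square root cancellation inside every group, for all balls simultaneously. The modes then contribute about $\delta^{-1/2}$, whatever the dimension.

\subsection{Discs: below Hardy's exponent.}
The argument just described adds the different groups in absolute value. By the mechanism behind \eqref{e.hardy}, one cannot expect cancellation between them. Our main result shows that the resulting exponent $1/4$ can nevertheless be beaten.

\begin{theorem}\label{t.2}
Let $d=2$. For every $N\ge3$ there is a set $Z\subset\Omega$ of $N$ points with
$$D_{\rho,R}(Z)\lesssim N^{-\frac34}(\log N)^{\frac3{14}}(\log\log N)^2.$$
\end{theorem}

The idea is to hide most of the modes from any given disc. We now also rotate the pieces of the lattice. A mode $\xi$ contributes to the discrepancy of a disc only through those pieces in which the rotated vector $\xi$ is normal to the boundary circle. The number of such pieces is about $1$ on average. By choosing the rotations at $k$ different scales, we make this number behave like the $k$-th generation of a critical branching process: it is usually $0$, and it is of order $k$ with probability about $1/k$. Square root cancellation among the pieces then gains a factor $k^{-1/2}$.

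The random choice of directions is borrowed from the Kakeya construction of Bateman and Katz \cite{BK}. To make the cancellation hold for all discs at once, we need rotations which are rational with a small common denominator.

\subsection{Spherical caps.}
Let $\kappa_2=\frac3{14}$ and $\kappa_d=\frac14$ for $d\ge3$, and let $\sigma$ be the normalized surface measure on $\Sp^d$. Stereographic projection transfers our bounds to the sphere.

\begin{theorem}\label{t.3}
Let $d\ge2$ and $0<\gamma<\pi/2$. For every $N\ge3$ there is a set $Z\subset\Sp^d$ of $N$ points such that
$$\left|\frac1N\,\#(Z\cap C)-\sigma(C)\right|\lesssim_{d,\gamma}N^{-\frac12-\frac1{2d}}(\log N)^{\kappa_d}(\log\log N)^2$$
for all spherical caps $C$ whose geodesic radius $r$ satisfies $|r-\pi/2|\ge\gamma$.
\end{theorem}

The proof, together with the consequences for tori and hyperbolic manifolds, is in \S\ref{s.cor}. These results do not close the gap in \eqref{e.beck}. We do not improve the lower bound, we have no reason to believe that $3/14$ is optimal, and our method does not reach caps close to a hemisphere.

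\section{Balls in every dimension: proof of Theorem \ref{t.1}}\label{s.1}

We write $e(t)=e^{2\pi it}$, $\wh f(\xi)=\int f(y)e(-\xi\cdot y)\,dy$ and $\omega^\circ=\omega/|\omega|$. We begin with two standard facts. The first is Beck's upper bound for an arbitrary measure, which we will apply to a small fraction of the mass.

\begin{lem}\label{l.mww}
Let $\nu$ be an absolutely continuous measure on $\Omega$ whose total mass is a positive integer $n$. There is an $n$-point set $Y\subset\Omega$, which may be chosen to avoid any given finite set, such that for every ball $B$
$$|\#(Y\cap B)-\nu(B)|\lesssim_d n^{\frac12-\frac1{2d}}\sqrt{\log(2n)}.$$
\end{lem}

\begin{proof}
Balls in $\R^d$ have dual shatter function $O(m^d)$. By the theorem of Matou\v{s}ek, Welzl and Wernisch \cite{MWW} (see also \cite[Chapter 5]{mat}), every set of $m$ points therefore has a two-coloring with imbalance $O\big(m^{\frac12-\frac1{2d}}\sqrt{\log(2m)}\big)$ in every ball. Some ball contains all the points, so for even $m$ we can make the color classes equal at the cost of a constant factor.

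Take $2^jn$ independent samples from $\nu/n$. By the Vapnik--Chervonenkis theorem, for large $j$ we may assume that they approximate $\nu/n$ within $1/n$ on all balls. Now pass to a color class $j$ times. The total error, in the normalization of the lemma, is
$$\lesssim 1+\sum_{i\ge1}2^{-i}(2^in)^{\frac12-\frac1{2d}}\sqrt{\log(2^{i+1}n)},$$
which is of the required order.
\end{proof}

The second fact says that a plane wave sees only the two boundary points of a ball at which its frequency is normal to the boundary.

\begin{lem}\label{l.phase}
Let $\chi\in C_c^\infty(\R^d)$ satisfy $|\wh\chi(\zeta)|\le A(1+|\zeta|)^{-3d-3}$, and put $c_\pm=\frac1{2\pi}e(\mp\frac{d+1}8)$. For $0<r\le1$ and $|\omega|\ge1$,
$$\int_{B(x,r)}\chi(y)e(\omega\cdot y)\,dy=\frac{r^{\frac{d-1}2}}{|\omega|^{\frac{d+1}2}}\sum_\pm c_\pm\,\chi(x\pm r\omega^\circ)\,e(\omega\cdot x\pm r|\omega|)+O_d\Big(A|\omega|^{-\frac{d+2}2}\Big).$$
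\end{lem}

\begin{proof}
We have $\int_{B(0,r)}e(\omega\cdot y)\,dy=(r/|\omega|)^{d/2}J_{d/2}(2\pi r|\omega|)$ and, for all $t>0$,
$$J_{d/2}(t)=\sqrt{2/(\pi t)}\,\cos\big(t-(d+1)\pi/4\big)+O(1/t).$$
This gives the formula with $\chi$ and $A$ replaced by $1$, for every $\omega\neq0$. In general, write $\chi(y)=\int\wh\chi(\zeta)e(\zeta\cdot y)\,d\zeta$. The range $|\zeta|>|\omega|/2$ contributes $O(A|\omega|^{-2d-3})$. For $|\zeta|\le|\omega|/2$ apply the first case at frequency $\omega+\zeta$, and use
$$|\omega+\zeta|=|\omega|+\omega^\circ\cdot\zeta+O(|\zeta|^2/|\omega|).$$
Replacing the amplitude and the phase by their main terms costs $O\big((1+|\zeta|)^2|\omega|^{-\frac{d+3}2}\big)$. Integrating against $\wh\chi$ and applying Fourier inversion finishes the proof.
\end{proof}

We now describe a construction which is used for both theorems. After a dilation we may assume that $R=1/2$. We may also assume that $N$ is large. Set
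$$L=N^{1/d},\qquad P=\lceil(\log N)^2\rceil,\qquad \ell=\log\log N,\qquad \eta=P^{-2},$$
and let $s$ be the power of two with $P^{-4}/2<s\le P^{-4}$. The parameter $\delta\in[1/\log N,1]$ will be chosen later. We fix two auxiliary functions.
\begin{itemize}
\item $\phi$ is a smooth radial probability density, supported in the unit ball, with $|\wh\phi(\xi)|\lesssim e^{-\sqrt{|\xi|}}$. A suitable Gevrey bump has this property.
\item $\psi:\R^d\to[0,1]$ is smooth and $\Z^d$-periodic, with $|\partial^\alpha\psi|\lesssim_\alpha\eta^{-|\alpha|}$. It vanishes within distance $\eta$ of the hyperplanes $\{y_j\in\Z\}$ and equals $1$ at distance at least $2\eta$ from all of them.
\end{itemize}

A \emph{cell} is a dyadic cube of side $s$ whose closure lies in $\Omega$. The cells cover all of $\Omega$ except for a set of measure $O(s)$. For a cell $Q$ put
$$a_Q=\big\lfloor P\,(\textstyle\inf_Q\rho)^{1/d}\big\rfloor,\qquad L_Q=a_QL/P.$$
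Then $a_Q\asymp P$, $L_Q\asymp L$, and
\begin{equation}\label{e.dens}
0\le N\rho-L_Q^d\lesssim N/P\qquad\text{on }Q.
\end{equation}
We will also use that two nonzero integer vectors of length at most $P$ with different directions satisfy $|\xi_1^\circ-\xi_2^\circ|\ge P^{-2}$. Consequently, for any $x$ and any rotation $O$:
\begin{equation}\label{e.sep}
\begin{gathered}
\text{if $r\ge1/P$, then $x+rO\xi_1^\circ$ and $x+rO\xi_2^\circ$}\\
\text{lie in different dyadic cubes of side $s$.}
\end{gathered}
\end{equation}

A \emph{mosaic} is a finite family of quadruples $(Q_i,\chi_i,O_i,v_i)$. Here $Q_i$ is a cell, $\chi_i$ is a smooth function with values in $[0,1]$ supported in the interior of $Q_i$, $O_i$ is a rotation, and $v_i\in[0,1]^d$. We require the following.
\begin{enumerate}
\item[(M1)] The $\chi_i$ have disjoint supports, and the $O_i$ take at most $\exp((\log N)^{1/3})$ different values.
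\item[(M2)] For some $A=N^{o(1)}$, there are at most $A$ indices $i$, and $|\wh{\chi_i}(\zeta)|\le A(1+|\zeta|)^{-3d-3}$ for each of them.
\item[(M3)] If $U_i$ is the set of points whose $L^{-1/2}$-neighborhood lies in $\{\chi_i=1\}$, then $|\Omega\setminus\bigcup_iU_i|\lesssim1/P$.
\end{enumerate}
Write $L_i=L_{Q_i}$. The $i$-th piece of the mosaic carries the lattice $\Gamma_i=L_i^{-1}O_i(\Z^d-v_i)$. For $\xi\in\Z^d\setminus\{0\}$ define
\begin{align}
S_\xi(x,r)&=\sum_i(L_i/L)^{\frac{d-1}2}\,\chi_i(x+rO_i\xi^\circ)\,e\big(L_iO_i\xi\cdot x+L_ir|\xi|+\xi\cdot v_i\big),\label{e.S}\\
W(x,r)&=r^{\frac{d-1}2}\sum_{0<|\xi|\le P}\wh\phi(\delta\xi)\,|\xi|^{-\frac{d+1}2}\,S_\xi(x,r).\notag
\end{align}
Both vanish for $r\le1$ unless $x$ is within distance $1$ of $\Omega$. Let $\|W\|$ be the supremum of $|W(x,r)|$ over $x\in\R^d$ and $0<r\le1$.

\begin{lem}\label{l.mosaic}
For every mosaic there is a set $Z\subset\Omega$ of $N$ points with
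$$D_{\rho,1/2}(Z)\lesssim N^{-\frac12-\frac1{2d}}\Big(\|W\|+\sqrt{\delta\log N}\Big).$$
\end{lem}

\begin{proof}
We first build a measure with small discrepancy. For $p\in\Gamma_i$ let
$$\phi_{i,p}(y)=(L_i/\delta)^d\,\phi\big(L_i(y-p)/\delta\big),$$
and let $\mu$ be the measure on $\Omega$ with density
$$N\rho+\sum_i\chi_i\cdot\Big(\sum_{p\in\Gamma_i}\phi_{i,p}-L_i^d\Big).$$
This is nonnegative by \eqref{e.dens} and (M1). By Poisson summation it equals
$$N\rho(y)+\sum_iL_i^d\,\chi_i(y)\sum_{\xi\ne0}\wh\phi(\delta\xi)\,e(L_iO_i\xi\cdot y+\xi\cdot v_i).$$
In particular, (M2) gives $\mu(\Omega)=N+o(1)$.

Integrate over a ball of radius $r\le1$ and apply Lemma \ref{l.phase} to each term. The errors add up to $O\big(A^2\delta^{-d}L^{\frac{d-2}2}\big)=o\big(L^{\frac{d-1}2}\big)$. The term with the sign $-$ at $\xi$ is the complex conjugate of the term with the sign $+$ at $-\xi$. By (M1), at most one index $i$ for each rotation contributes to \eqref{e.S}, so
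\begin{equation}\label{e.triv}
|S_\xi|\lesssim\exp\big((\log N)^{1/3}\big).
\end{equation}
Since $\delta P\ge\log N$, we also have $\sum_{|\xi|>P}|\wh\phi(\delta\xi)|\lesssim\delta^{-d}\exp(-\frac12\sqrt{\log N})$. Thus the frequencies $|\xi|>P$ are negligible, and
\begin{equation}\label{e.Delta}
\Delta:=\sup_{x,\ r\le1}\big|\mu(B(x,r))-N\rho(B(x,r))\big|\lesssim L^{\frac{d-1}2}\big(\|W\|+1\big).
\end{equation}
By \eqref{e.triv} we have $\|W\|\le N^{o(1)}$, and hence $\Delta\le\delta L^{d-1}$.

Next we turn most of $\mu$ into points. Call $p\in\Gamma_i$ \emph{good} if $\chi_i=1$ on the support of $\phi_{i,p}$. Let $N_1$ be the total number of good points, and let $\mu_1\le\mu$ be the sum of their measures $\phi_{i,p}(y)\,dy$. Every point of $\Gamma_i$ whose fundamental cube meets $U_i$ is good. So (M3) and \eqref{e.dens} give
$$N_1\ge\sum_iL_i^d|U_i|\ge N-O(N/P).$$
Also $N_1\le N$, because $N_1\le\mu(\Omega)<N+1$. Choose one random point from each good density $\phi_{i,p}$, independently, and let $Z_1$ be the set of these $N_1$ points.

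Fix a ball $B$ of radius at most $3/4$. Only the densities whose support meets $\partial B$ contribute randomness to $\#(Z_1\cap B)$. They are all supported in a spherical shell of width $O(\delta/L)$, so their number is at most the $\mu$-measure of this shell. By \eqref{e.Delta} this is $\lesssim\delta L^{d-1}+\Delta\lesssim\delta L^{d-1}$. Hoeffding's inequality therefore shows that
\begin{equation}\label{e.hoef}
|\#(Z_1\cap B)-\mu_1(B)|\lesssim L^{\frac{d-1}2}\sqrt{\delta\log N}
\end{equation}
outside an event of probability $N^{-C}$, where $C$ is as large as we please.

There is a family of $N^{O(1)}$ balls of radius at most $3/4$, together with the empty set, with the following property: every ball of radius at most $1/2$ that meets $\Omega$ lies between two members $B^-\subset B^+$ with $|B^+\setminus B^-|\lesssim1/N$. For such a pair, $\mu_1(B^+\setminus B^-)\lesssim1+\Delta$. We choose $Z_1$ so that \eqref{e.hoef} holds on this family. Then \eqref{e.hoef} holds for all balls of radius at most $1/2$, with an additional error $O(1+\Delta)$.

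Finally, $\mu-\mu_1$ has mass $n+o(1)$, where $n=N-N_1\lesssim N/P$. If $n=0$, we take $Z=Z_1$. Otherwise we rescale $\mu-\mu_1$ to have mass $n$, and Lemma \ref{l.mww} supplies the remaining $n$ points with an error
$$\lesssim(N/P)^{\frac12-\frac1{2d}}\sqrt{\log N}\le L^{\frac{d-1}2}P^{-\frac14}\sqrt{\log N}\le L^{\frac{d-1}2}.$$
Add the errors, divide by $N$, and recall that $\delta\log N\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.1}]
We use one piece for each cell $Q$, with $\chi_Q(y)=\mathbf 1_Q(y)\psi(y/s)$, no rotation, and independent uniform shifts $v_Q\in[0,1]^d$. This is a mosaic with $A=P^{O(1)}$. Here $|S_\xi|\lesssim1$, so for $r\le1/P$ we have $|W|\lesssim(rP)^{\frac{d-1}2}\le1$.

Let $r\ge1/P$. For $1\le n\le P^2$, let $\mathcal N(n)$ be the number of $\xi\in\Z^d$ with $|\xi|^2=n$. For $u\in\T^d$ and $\theta\in\T$ put
$$G_n(x,r,u,\theta)=\sum_{|\xi|^2=n}\ \sum_Q(a_Q/P)^{\frac{d-1}2}\chi_Q(x+r\xi^\circ)\,e\big(a_Q(\xi\cdot u+\theta)+\xi\cdot v_Q\big).$$
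This is well defined because the $a_Q$ are integers, and
$$\sum_{|\xi|^2=n}S_\xi(x,r)=G_n\big(x,\,r,\,Lx/P,\,Lr\sqrt n/P\big).$$
The point of the extra variables is that $G_n$ has Lipschitz constant $P^{O(1)}$: the large parameter $L$ has disappeared.

For each $\xi$ at most one cell contributes to $G_n$. Different vectors of the same length have different directions, so by \eqref{e.sep} they use different cells. Thus $G_n(x,r,u,\theta)$ is a sum of at most $\mathcal N(n)$ independent bounded random variables of mean zero. We apply Hoeffding's inequality, for all $n\le P^2$, on a net of $P^{O(1)}$ values of $(x,r,u,\theta)$. Since $\log P\asymp\ell$, we obtain a choice of shifts for which
$$|G_n(x,r,u,\theta)|\lesssim\sqrt{\ell\,\mathcal N(n)}$$
for all $n\le P^2$, all $r\in[1/P,1]$ and all $x,u,\theta$.

By the Cauchy--Schwarz inequality, $\sum_{n\le T^2}\sqrt{\mathcal N(n)}\lesssim T^{1+\frac d2}$. Since $\wh\phi$ is radial, we can sum over dyadic ranges of $|\xi|$ to get
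$$\|W\|\lesssim1+\sqrt\ell\sum_{T=1,2,4,\dots}T^{-\frac{d+1}2}\,T^{1+\frac d2}\,e^{-\sqrt{\delta T/2}}\lesssim\sqrt{\ell/\delta}.$$
The theorem follows from Lemma \ref{l.mosaic} with $\delta=(\log N)^{-1/2}$.
\end{proof}

\section{An improved bound for discs: proof of Theorem \ref{t.2}}

Throughout this section $d=2$. We first construct the rotations. They should form a binary tree of well separated clusters, and they should have a small common denominator.

Words are finite strings of the digits $0$ and $1$. The letter $\eps$ always denotes a word of length $k$, and $w\prec\eps$ means that $w$ is a proper, possibly empty, prefix of $\eps$.

\begin{lem}\label{l.tree}
Let $M$ be a sufficiently large integer and let $1\le k\le M$. There are an integer $q$ with $\log q\lesssim k(\log M)^2$, angles $\alpha_\eps$ lying in an interval of length $1/M$, and numbers $t_w\ge1/q$ for the words $w$ of length less than $k$, with the following properties.
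\begin{enumerate}
\item[(i)] If $O_\eps$ is the rotation by $\alpha_\eps$, then $qO_\eps$ is an integer matrix.
\item[(ii)] Let $I_w=\{\alpha_\eps:\eps\text{ begins with }w\}$. Then $I_{w0}$ and $I_{w1}$ have diameter at most $t_w/M$, and they are at distance at least $t_w$ from each other.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q$ be the product of the first $J=\lceil5k\log_2M\rceil$ primes congruent to $1$ modulo $4$. Then $\log q\lesssim J\log J\lesssim k(\log M)^2$. The circle $|z|=q$ contains $4\cdot3^J\ge M^{5k}$ Gaussian integers. Their arguments satisfy (i) and are $1/q$-separated. At least $M^{3k}$ of these arguments lie in one interval of length $1/M$.

We claim that any set of $n\ge M^3$ of these angles contains two subsets of at least $n/M^3$ elements each, with diameters at most $t/M$ and mutual distance at least $t$, for some $t\ge1/q$. Applying the claim $k$ times, and then picking one element from each of the $2^k$ final sets, proves the lemma.

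To prove the claim, put $T=\lceil\log_2q\rceil+1$. For large $M$ we have $8T\le M^2$, so $h=\lfloor n/(4T)\rfloor\ge n/M^2$. For $0\le j\le T$, let $H_j$ be the convex hull of our set after its $jh$ smallest and $jh$ largest elements have been removed. Then $|H_0|\le1$. Also $|H_T|\ge1/q$, because at least two elements remain. Hence $t:=|H_{j+1}|\ge|H_j|/2$ for some $j<T$, and $t\ge1/q$.

In passing from $H_j$ to $H_{j+1}$ we removed two groups of $h$ elements. They lie on opposite sides of $H_{j+1}$, each in an interval of length at most $t$. Each group contains at least $h/M$ elements in an interval of length $t/M$. This proves the claim.
\end{proof}

We apply Lemma \ref{l.tree} with
$$k=\lceil(\log N)^{1/7}\rceil,\qquad M=P^7,$$
and we put $E=k\ell^2$, so that $\log q\lesssim E$. Let $s_w$ be the power of two with
\begin{equation}\label{e.sw}
\frac{t_w}{8P}<s_w\le\frac{t_w}{4P}.
\end{equation}
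By (ii) we have $t_\emptyset\le1/M$, and $t_{wc}\le t_w/M$ for $c\in\{0,1\}$. So the numbers $s_w$ decrease along every branch of the tree, they are smaller than $s$, and they are at least $e^{-O(E)}$. Let $K_w(y)$ be the half-open dyadic square of side $s_w$ that contains $y$.

For every word $w$ of length less than $k$ and every dyadic square $K$ of side $s_w$, take an independent fair bit $b(w,K)$. These bits assign a label $\eps(y)$ to every point $y$ of the plane. We start with the empty word and, as long as the current word $w$ has length less than $k$, we append the digit $b(w,K_w(y))$. The set of points whose label begins with $wc$ is a union of dyadic squares of side $s_w$.

Our mosaic has one piece for each cell $Q$ and each word $\eps$. Its rotation is $O_\eps$ and its cutoff is
$$\chi_{Q,\eps}(y)=\mathbf 1\{y\in Q,\ \eps(y)=\eps\}\ \psi(y/s)\prod_{w\prec\eps}\psi(y/s_w).$$
The shifts $v_{Q,\eps}$ are uniform in $[0,1]^2$, independent of each other and of the bits.

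This is a mosaic for every outcome of the random choices. The cutoffs are smooth and have disjoint supports, since the indicator function jumps only on grid lines near which the last factor of the product vanishes. There are $2^k$ rotations, so (M1) holds. The derivatives of any fixed order are $e^{O(E)}$, so (M2) holds with $A=e^{O(E)}$. For (M3), remove from each square, at each of the $k+1$ stages of subdivision, the points whose distance to its boundary is at most $3\eta$ times its side length. This removes a set of measure $O(k\eta)=O(1/P)$. Every remaining point of a cell lies in one of the sets $U_i$, because $\eta s_w>L^{-1/2}$.

Given $x$, $r\in(0,1]$ and $\xi\in\Z^2\setminus\{0\}$, put $y_\eps=x+rO_\eps\xi^\circ$. For $u\in\T^2$ define
$$g_\xi(x,r,u)=\sum_Q\bigg|\sum_\eps\chi_{Q,\eps}(y_\eps)\,e\big(a_Q\,(qO_\eps\xi)\cdot u+\xi\cdot v_{Q,\eps}\big)\bigg|.$$
This is well defined because $qO_\eps\xi\in\Z^2$. The factor $e(L_Qr|\xi|)$ in \eqref{e.S} does not depend on $\eps$, so
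\begin{equation}\label{e.Sg}
|S_\xi(x,r)|\lesssim g_\xi\big(x,\,r,\,Lx/(Pq)\big).
\end{equation}
The next lemma is the heart of the proof. Let $\lambda=\sqrt{\log(1+1/k)}\asymp k^{-1/2}$.

\begin{lem}\label{l.branch}
Fix $x,r,u$ and $\xi$. Then $g_\xi=g_\xi(x,r,u)$ depends only on the bits and shifts that belong to the dyadic square of side $s$ containing $x+rO_{0\dots0}\,\xi^\circ$. Moreover,
$$\E\,e^{\lambda g_\xi}\le13\quad\text{for all }r\le1,\qquad\E\,e^{\lambda g_\xi}\le1+\frac{24}k\quad\text{for }\frac1P\le r\le1.$$
\end{lem}

\begin{proof}
If $\chi_{Q,\eps}(y_\eps)\ne0$, then $y_\eps$ is at distance at least $\eta s$ from $\partial Q$. On the other hand, $|y_\eps-y_{0\dots0}|\le1/M<\eta s$. So only the cell containing $y_{0\dots0}$ can contribute to $g_\xi$. This proves the first assertion.

For a nonempty word $w$ let $y_w=y_{w0\dots0}$, where $w$ is padded with zeros to length $k$. For $c\in\{0,1\}$, call the word $wc$ \emph{open} if
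$$b\big(w,K_w(y_{wc})\big)=c.$$
Let $m$ be the number of words $\eps$ all of whose nonempty prefixes, including $\eps$ itself, are open.

We claim that $g_\xi$ has at most $m$ nonzero terms. Suppose that $\chi_{Q,\eps}(y_\eps)\ne0$, and let $wc$ be a prefix of $\eps$. Then $y_\eps$ is at distance at least $\eta s_w$ from the boundary of $K_w(y_\eps)$. By Lemma \ref{l.tree} and \eqref{e.sw},
$$|y_\eps-y_{wc}|\le t_w/M<\eta s_w.$$
Hence $K_w(y_{wc})=K_w(y_\eps)$. Since $y_\eps$ has label $\eps$, the word $wc$ is open. This proves the claim.

The bits attached to different words $w$ are independent. For a given $w$ there are two cases. If $K_w(y_{w0})\ne K_w(y_{w1})$, then $w0$ and $w1$ are open independently, with probability $1/2$ each. If the two squares coincide, then exactly one of $w0$, $w1$ is open. For $r\ge1/P$ the first case always occurs, because
$$|y_{w0}-y_{w1}|\ge rt_w/2\ge2s_w.$$
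Thus for $r\ge1/P$ the variable $m$ is the $k$-th generation of a critical Galton--Watson process.

We need two classical estimates for this process. Let $m_w$ be the number of open paths from $w$ to words of length $k$, and let $1+h_j$ be the maximum of $\E(1+1/k)^{m_w}$ over the words $w$ of length $k-j$. Then $h_0=1/k$, and in both of the above cases $1+h_{j+1}\le(1+h_j/2)^2$. It follows that $1/h_{j+1}\ge1/h_j-1/4$, whence
\begin{equation}\label{e.mgf}
\E(1+1/k)^m\le1+2/k\qquad\text{for all }r\le1.
\end{equation}
For $r\ge1/P$, the probability $p_j$ of surviving $j$ generations satisfies $p_{j+1}=p_j-p_j^2/4$. It follows that $1/p_{j+1}\ge1/p_j+1/4$, whence
\begin{equation}\label{e.surv}
\Prob(m>0)\le4/k\qquad\text{for }1/P\le r\le1.
\end{equation}

Now condition on the bits. Then $g_\xi$ is the modulus of a sum of at most $m$ independent complex random variables of mean zero and modulus at most $1$. Use $|z|\le\max(\pm\operatorname{Re}z\pm\operatorname{Im}z)$ and apply Hoeffding's lemma to each of the four choices of signs. This shows that the conditional expectation of $e^{\lambda g_\xi}$ is at most $4e^{\lambda^2m}=4(1+1/k)^m$. If $m=0$, then $g_\xi=0$. Therefore, by \eqref{e.mgf},
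$$\E\,e^{\lambda g_\xi}-1\le4\,\E\big[\mathbf 1_{m>0}(1+1/k)^m\big]\le4\Big(\frac2k+\Prob(m>0)\Big).$$
The right-hand side is always at most $12$. By \eqref{e.surv}, it is at most $24/k$ when $r\ge1/P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.2}]
Put $\beta_\xi=\frac13|\xi|^{-3/2}e^{-\sqrt{\delta|\xi|}}$ and
$$F(x,r,u)=r^{\frac12}\sum_{0<|\xi|\le P}\beta_\xi\,g_\xi(x,r,u),\qquad\Sigma=\sum_{0<|\xi|\le P}\beta_\xi\lesssim\delta^{-\frac12}.$$
By \eqref{e.Sg}, $\|W\|\lesssim\sup F$. We claim that for every fixed $(x,r,u)$
\begin{equation}\label{e.F}
\E\,e^{\lambda F(x,r,u)}\le13\,e^{24\Sigma/k}.
\end{equation}
We use the following consequence of convexity: if $\theta_j\ge0$ and $\sum\theta_j\le1$, then
\begin{equation}\label{e.conv}
e^{\sum\theta_jz_j}-1\le\sum\theta_j(e^{z_j}-1).
\end{equation}
If $r<1/P$, then $r^{1/2}\Sigma\le1$ for large $N$. In this case \eqref{e.F} follows from \eqref{e.conv} and the first bound of Lemma \ref{l.branch}.

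If $r\ge1/P$, we group the vectors $\xi$ by direction. The weights $\beta_\xi$ in one direction add up to at most $\zeta(3/2)/3<1$, so \eqref{e.conv} applies within each direction. Different directions give independent contributions, by \eqref{e.sep} and the first assertion of Lemma \ref{l.branch}. Hence the second bound of that lemma yields
$$\E\,e^{\lambda F}\le\prod_{\omega}\bigg(1+\frac{24}k\sum_{\xi^\circ=\omega}\beta_\xi\bigg)\le e^{24\Sigma/k},$$
where $\omega$ runs over the directions. This proves \eqref{e.F}.

For every outcome of the random choices, $r^{-1/2}F$ and its Lipschitz constant in $(x,r,u)$ are bounded by $e^{O(E)}$. This is where the bound on the common denominator $q$ is essential. Also $F$ vanishes unless $x$ is within distance $1$ of $\Omega$. So there is a deterministic set of $e^{O(E)}$ triples $(x,r,u)$ on which the maximum of $F$ is at least $\sup F-1$. By \eqref{e.F}, Markov's inequality and a union bound over this set, there is a choice of bits and shifts for which
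$$\|W\|\lesssim\sup F\lesssim\frac1\lambda\Big(\frac\Sigma k+E\Big)\lesssim\frac1{\sqrt{k\delta}}+k^{\frac32}\ell^2.$$
Lemma \ref{l.mosaic} now gives a set $Z$ with
$$D_{\rho,1/2}(Z)\lesssim N^{-\frac34}\Big(\frac1{\sqrt{k\delta}}+k^{\frac32}\ell^2+\sqrt{\delta\log N}\Big).$$
Recall that $k\asymp(\log N)^{1/7}$, and choose $\delta=(\log N)^{-4/7}$. Each of the three terms is then $O\big((\log N)^{3/14}\ell^2\big)$.
\end{proof}

\section{Some corollaries for the torus, hyperbolic manifolds and the sphere}\label{s.cor}

We first return to the problem \eqref{e.beck}.

\begin{corollary}\label{c.torus}
For $d\ge2$ and $N\ge3$ there is a set $Z\subset\T^d$ of $N$ points with
$$D(Z)\lesssim_d N^{-\frac12-\frac1{2d}}(\log N)^{\kappa_d}(\log\log N)^2.$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{t.1} or Theorem \ref{t.2} with $\Omega=(0,1)^d$, $\rho=1$ and $R=1/2$. The preimage in $\R^d$ of a ball of radius at most $1/2$ is a union of Euclidean balls. Only $O_d(1)$ of them meet $\Omega$, and any two have at most one point in common.
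\end{proof}

Comparing with \eqref{e.hardy}, we see that for infinitely many $N$ these sets in $\T^2$ have smaller disc discrepancy than the square grid, by a factor of at least $(\log N)^{\frac1{28}-o(1)}$. In particular, Hardy's $\Omega$-theorem does not extend to arbitrary point sets.

The freedom to choose $\rho$ lets us treat curved spaces whose balls are Euclidean balls in suitable coordinates.

\begin{corollary}\label{c.hyp}
Let $X$ be a compact hyperbolic manifold of dimension $d\ge2$, with normalized volume measure $\operatorname{vol}$. For every $N\ge3$ there is a set $Z\subset X$ of $N$ points such that
$$\left|\frac1N\,\#(Z\cap B)-\operatorname{vol}(B)\right|\lesssim_X N^{-\frac12-\frac1{2d}}(\log N)^{\kappa_d}(\log\log N)^2$$
for all geodesic balls $B$ of radius less than the injectivity radius of $X$.
\end{corollary}

\begin{proof}
Let $\Omega$ be the interior of a Dirichlet fundamental domain in the Poincar\'e ball model, and let $\rho$ be the normalized hyperbolic density on it. The preimage of $B$ is a disjoint union of hyperbolic balls, of which $O_X(1)$ meet $\Omega$. Each is a Euclidean ball of radius at most $1$. So Theorems \ref{t.1} and \ref{t.2} apply with $R=1$.
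\end{proof}

It remains to treat the sphere.

\begin{proof}[Proof of Theorem \ref{t.3}]
Divide $\Sp^d$, up to a null set, into finitely many open convex spherical polytopes $V_j$ of diameter less than $\gamma$, and pick points $p_j\in V_j$. Stereographic projection from $-p_j$ maps $V_j$ to a bounded domain $\Omega_j$ whose boundary lies in finitely many spheres and hyperplanes. It maps the normalized restriction of $\sigma$ to a smooth density $\rho_j$ which is bounded away from zero.

A cap of radius at most $\pi/2-\gamma$ which meets $V_j$ lies within distance $\pi-\gamma$ of $p_j$. Its image is therefore a Euclidean ball of radius at most $R=\cot(\gamma/2)$.

We may assume that $N$ is large. Choose integers $N_j$ with $\sum N_j=N$ and $|N_j-N\sigma(V_j)|\le1$. Place $N_j$ points in each $\Omega_j$ by Theorem \ref{t.1} or Theorem \ref{t.2}, and pull them back to the sphere. Adding the errors over $j$ proves the estimate for caps of radius at most $\pi/2-\gamma$. The complement of a cap of radius at least $\pi/2+\gamma$ is an increasing union of such caps, so the estimate holds for these as well.
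\end{proof}

\noindent\emph{Remark:} The restriction on the radius is needed for this argument. A circle passing through $V_j$ and near $-p_j$ projects to an almost straight line, and such a line can run along the rows of the lattices in the mosaic.

\end{document}
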